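\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{\textbf{Non-vanishing of quadratic and Kummer $L$-functions over $\F_q(X)$ at any fixed point of the critical line}}
\author{Claude}
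\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a finite field $\F_q$, a prime $\ell$ dividing $q-1$ and a point $s$ of the critical line. We show that $L(s,\chi)\neq 0$ for $100\%$ of the primitive Dirichlet characters $\chi$ of order $\ell$ of $\F_q[X]$. For $\ell=2$ this proves the conjecture stated by Koymans, Pagano and Shusterman \cite{KPS}, whose case $s=1/2$ was settled by them and by Shen \cite{Shen}. It follows that almost all quadratic twists of a constant abelian variety over $\F_q(X)$ have rank zero.
\end{abstract}

\subsection*{Introduction}

Chowla conjectured in \cite{Cho} that $L(1/2,\chi)\neq 0$ for every quadratic Dirichlet character $\chi$. Soundararajan \cite{Sou} proved this for at least $87.5\%$ of the characters $\chi_{8d}$. Over $\F_q[X]$, with $q$ odd, one attaches to each squarefree polynomial $D$ the function
$$L(s,\chi_D)=\sum_{f \text{ monic}}\left(\frac Df\right)q^{-s\deg f},$$
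and here Li \cite{Li} found infinitely many $D$ with $L(1/2,\chi_D)=0$. One can therefore only expect zeros at a given point to be rare. The precise expectation is stated as Conjecture 1 in \cite{KPS}: for every odd $q$ and every $s$ with $\operatorname{Re}(s)=1/2$, the proportion $\delta_q(s;n)$ of squarefree $D$ of degree $n$ with $L(s,\chi_D)\neq0$ tends to $1$ as $n\to+\infty$.

Analytic methods give a positive proportion. Using the one-level density, Bui and Florea \cite{BF} obtained more than $94\%$ at the central point, and David, Florea and Lal\'in (\cite{DFL1}, \cite{DFL2}) obtained positive proportions for characters of higher order. Ellenberg, Li and Shusterman \cite{ELS} treated an arbitrary point $s$ through the torsion of Jacobians. Their lower bound for $\delta_q(s;n)$ approaches $1$ when $q$ grows, but not for fixed $q$.

In recent work, Koymans, Pagano and Shusterman \cite{KPS} proved the conjecture for $s=1/2$, $q\equiv1 \bmod 8$ and $n$ odd. They extended the $2$-adic method of Smith \cite{Smi} to pairings which have to be evaluated on the diagonal. Shen \cite{Shen} then settled the case $s=1/2$ over every global function field of odd characteristic. He avoids the diagonal by using that a central zero has even multiplicity, and he points out that the other points of the critical line lie beyond this argument.

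In this paper we prove the whole conjecture, together with its analogue for characters of any prime order $\ell$ dividing $q-1$. The general plan is Smith's: one varies several prime factors of $D$ in a product set and studies iterated differences $\ell$-adically. From \cite{KPS} and \cite{Shen} we take the use of cocycles with prescribed values on generators. From \cite{Shen} we take the division of the varying primes into $k$ primes where the cocycles vanish and two further primes $P$ and $B$. The idea that on the diagonal one should look one power of $2$ further is due to \cite{KPS}.

We add two ingredients. The first is a counting argument, based on the Chebotarev theorem in a single metabelian extension, which takes the place of governing expansions and of the repeated use of the Cauchy--Schwarz inequality. The second is a Hermitian form which measures the effect of changing one prime factor of $D$. Deforming a quadratic character to a quartic one shows that its diagonal is negligible. This allows us to treat simple zeros without any congruence condition on $q$ or $q^s$.

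\subsubsection*{Outline of the paper}

In Section \ref{S1} we state the main results and set up the probabilistic framework. In Section \ref{S2} we attach to $D$ a matrix which is singular when $L(s,\chi_D)=0$, and we construct a form preserved by Frobenius. In Section \ref{S3} we study the kernel of this matrix over the residue field. In Sections \ref{S41} to \ref{S43} we show that when two closely related polynomials both give almost singular matrices, a linear relation must hold between two explicit invariants. In Section \ref{S44} we show that these invariants are close to random, and we conclude in Section \ref{S45}.

\section{Zeros of Kummer $L$-functions at a fixed point}\label{S1}

\subsection{Notations and main results}

Throughout, $q$ is a prime power and $\ell$ is a prime dividing $q-1$. We fix an embedding of $\mu_\ell(\F_q)$ in $\C^\times$ and write $\chi_D(f)=(D/f)_\ell$ for the $\ell$-th power residue symbol. Let $\D_n$ be the set of polynomials
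$$D=Q_1^{e_1}\cdots Q_r^{e_r},\qquad 1\le e_i\le \ell-1,\qquad \deg(Q_1\cdots Q_r)=n,$$
where the $Q_i$ are distinct monic irreducible polynomials. By the reciprocity law, the primitive Dirichlet characters of order $\ell$ with conductor of degree $n$ are the $\chi_{(-1)^{\deg D}D}$ with $D\in\D_n$.

\begin{thml}\label{ThA}
Let $\operatorname{Re}(s)=1/2$ and $c\in\F_q^\times$. Then
$$\lim_{n\to+\infty}\frac{|\{D\in\D_n \mid L(s,\chi_{cD})=0\}|}{|\D_n|}=0.$$
In particular, $\delta_q(s;n)\to1$ for every odd $q$ and every $s$ on the critical line.
\end{thml}

The next two results are consequences of the case $\ell=2$. We write $J_D$ for the Jacobian of the curve $Y^2=D(X)$.

\begin{thml}\label{ThB}
Let $q$ be odd and let $\mathcal A$ be an abelian variety over $\F_q$. For all but $o(q^n)$ of the squarefree $D$ of degree $n$, we have $\operatorname{Hom}_{\F_q}(J_D,\mathcal A)=0$, and the quadratic twist of $\mathcal A$ by $D$ has rank zero over $\F_q(X)$.
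\end{thml}

\begin{thml}\label{ThC}
Let $q$ be odd and $b\geq1$. For all but $o(q^n)$ of the squarefree $D$ of degree $n$, the Jacobian $J_D$ has no non-zero abelian subvariety over $\F_q$ of dimension at most $b$.
\end{thml}

\begin{rmq}
Our proof uses a compactness argument and gives no rate of convergence. At $s=1/2$ and for $\ell=2$, the results of \cite{KPS} and \cite{Shen} save a power of $n$. We do not treat primes $\ell$ which do not divide $q-1$.
\end{rmq}

\subsection{Recollection on Frobenius eigenvalues}\label{S12}

Let $D\in\D_n$. The first cohomology group, with coefficients in $\overline\Q_\ell$, of the smooth projective curve $Y^\ell=D(X)$ over $\overline\F_q$ is a direct sum of spaces
$$H_\omega(D)=H^1(\mathbb P^1_{\overline\F_q},j_*\mathcal L_\omega).$$
Here $\omega$ runs over the primitive $\ell$-th roots of unity, and $\mathcal L_\omega$ is the Kummer sheaf of $D$ with local monodromy $\omega^{e_i}$ at the roots of $Q_i$. If $L(s,\chi_{cD})=0$ and $\operatorname{Re}(s)=1/2$, then $q^s$, multiplied by an $\ell$-th root of unity, is an eigenvalue $\alpha$ of geometric Frobenius on some $H_\omega(D)$. By Poincar\'e duality, $\beta=q/\alpha$ is then an eigenvalue on $H_{\omega^{-1}}(D)$ (see \cite[Chapters V and VI]{Mil}). Both $\alpha$ and $\beta$ are $\ell$-adic units different from $1$ and $q$.

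A given $s$ leads to finitely many pairs $(\alpha,\omega)$, and \emph{we fix one of them from now on}. We call $D$ \emph{resonant} if $\alpha$ is an eigenvalue on $H_\omega(D)$. Our goal is to show that resonant polynomials have density zero.

Let $\O$ be the ring of integers of $\Q_\ell(\alpha,\omega)$ and let $\pi$ be a uniformizer. We put $\lambda=\omega-1$, so that $q\equiv1\bmod\lambda$. We fix a multiple $g$ of $4\ell$ such that
$$\alpha^g\equiv\beta^g\equiv1 \bmod \lambda^2\pi.$$

We will use two consequences of the Riemann hypothesis for curves.

\begin{thm}[\cite{LN}, Theorem 5.41]\label{Weil}
Let $\psi$ be a character of order $\ell$ of $\F_{q^d}^\times$, and let $Q\in\F_{q^d}[X]$ be a monic polynomial with at most $n$ distinct roots which is not an $\ell$-th power. Then $|\sum_{\xi\in\F_{q^d}}\psi(Q(\xi))|\le nq^{d/2}$.
\end{thm}

The second one follows from \cite[Proposition 6.4.8]{FJ} and the Riemann--Hurwitz formula.

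\begin{thm}\label{Cheb}
Consider a tame Galois extension of $\F_q(X)$, ramified at no more than $b\ge1$ geometric points, with group $G$ and geometric Galois group $G_0$. Let $C\subset G$ be stable under conjugation. The proportion of the primes of degree $d$ which are unramified and have their Frobenius class in $C$ is at most $|C|/|G_0|+O(bd|G|^2q^{-d/2})$.
\end{thm}

\subsection{The probabilistic approach}

Choose $D$ uniformly in $\D_n$, order its prime factors at random, and choose a random root $\xi_i$ of each $Q_i$. We call $\xi=(\xi_1,\dots,\xi_r)$ a \emph{configuration}, we call the indices $1,\dots,r$ its \emph{positions}, and we put $d_i=\deg Q_i$.

\begin{defi}
A position $i$ is large if $d_i>\exp(\sqrt{\log n})$, and small otherwise. A large position with $e_i=1$ has type $0$ if $d_i\equiv0\bmod g$, and type $1$ if $d_i\equiv 1\bmod g$.

The shape of $\xi$ consists of $r$, of all the $d_i$ and $e_i$, and of the $\xi_i$ at small positions. It is regular if $r\le(\log n)^2$, if there are at most $(\log n)^{2/3}$ small positions, and if there are at least $(\log n)/3g$ positions of each of the two types.
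\end{defi}

\begin{lem}\label{Shape}
The shape is regular with probability $1-o(1)$.
\end{lem}

\begin{proof}
The generating series of $|\D_n|$ is $\prod_Q(1+(\ell-1)Z^{\deg Q})$. It equals $(1-qZ)^{1-\ell}$ times a function which is holomorphic for $|Z|<q^{-1/2}$ and non-zero at $1/q$. Hence $|\D_n|\sim c_0q^nn^{\ell-2}$ with $c_0>0$, and $\P(Q\mid D)\ll q^{-\deg Q}$. The first two conditions follow from Markov's inequality.

For primes $Q$ with $\exp(\sqrt{\log n})<\deg Q\le\sqrt n$, the same asymptotic formula shows that $Q$ divides $D$ exactly once with probability $(1+o(1))q^{-\deg Q}$. For two distinct such primes the joint probability is $(1+o(1))q^{-\deg QQ'}$. By Chebyshev's inequality, the number of such factors with degree in a given class modulo $g$ is $(1+o(1))(\log n)/2g$ with probability $1-o(1)$.
\end{proof}

From now on we condition on a regular shape, and all estimates are uniform in this shape. A quantity is \emph{negligible} if it is $O_A(\exp(-(\log n)^A))$ for every $A$. Up to a negligible error in total variation, the $\xi_i$ at large positions are independent, and uniform among the elements of degree $d_i$.

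\section{Recollection on the fundamental group and construction of the matrices}\label{S2}

\subsection{Generators and linking numbers}

Let $\Pi$ be the Galois group of the maximal pro-$\ell$ extension of $\overline\F_q(X)$ which is unramified outside $\infty$ and the points of degree at most $n$. We embed this extension in the field of Puiseux series in $1/X$, and we let $\varphi$ be the automorphism which raises the coefficients to the power $q$. The Galois group over $\F_q(X)$ is $\Pi\rtimes\varphi^{\widehat\Z}$.

By \cite[XIII, 2.12]{SGA}, the group $\Pi$ is free on inertia generators $\gamma_\xi$, one for each removed point $\xi\ne\infty$. Their product $\gamma_\infty$, in a suitable order, generates the inertia group at $\infty$ singled out by our embedding. We have $\varphi\gamma_\infty\varphi^{-1}=\gamma_\infty^q$, and $\varphi\gamma_\xi\varphi^{-1}$ is conjugate to $\gamma_{\xi^q}^{q}$. For $\xi$ of degree $d$, we fix $w_\xi\in\Pi$ such that $w_\xi^{-1}\varphi^d$ lies in the decomposition group attached to $\gamma_\xi$. It is then a Frobenius element at $\xi$, and
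\begin{equation}\label{tame}
\varphi^d\gamma_\xi\varphi^{-d}=w_\xi\gamma_\xi^{q^d}w_\xi^{-1}.
\end{equation}

Given a configuration, let $\Pi_\xi$ be the quotient of $\Pi$ obtained by killing the inertia at all finite points which are not roots of $D$. The elements
$$\sigma_{i,\nu}=\varphi^\nu\gamma_{\xi_i}\varphi^{-\nu}\qquad(1\le i\le r,\ 0\le\nu<d_i)$$
form a basis of its abelianization, so they generate it freely. The exponent sum of $\sigma_{i,\nu}$ in $\gamma_\infty$ is $q^{-\nu}$. We write $w_i=w_{\xi_i}$, and we let $\varepsilon_{j,\nu}(w_i)\in\F_\ell$ be the exponent sum of $\sigma_{j,\nu}$ in $w_i$. It depends only on $\xi_i$, $\xi_j$ and $\nu$.

Let $h_{ij}$ be the greatest common divisor of $d_i$, $d_j$ and the order of $\alpha$ modulo $\pi$. For $i\neq j$ we define the \emph{linking vector}
$$\lk_{ij}(a)=\sum_{\nu\equiv a \bmod h_{ij}}\varepsilon_{j,\nu}(w_i)\qquad(a\in\Z/h_{ij}\Z).$$

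\begin{lem}\label{Link}
The difference $\lk_{ij}(a)-\lk_{ji}(-a)$ depends only on the shape. If $i$ is large and all the other $\xi_j$ are given, then $(\lk_{ij})_{j\neq i}$ is uniformly distributed, up to a negligible error in total variation.
\end{lem}

\begin{proof}
Put $h=h_{ij}$ and $Q_{j,a}=\prod_{\nu\equiv a\bmod h}(X-\xi_j^{q^\nu})\in\F_{q^h}[X]$. Since $\varphi^{d_i}$ fixes $Q_{j,a}^{1/\ell}$, Kummer theory identifies $\lk_{ij}(a)$, through a fixed isomorphism $\F_\ell\simeq\mu_\ell$, with
$$Q_{j,a}(\xi_i)^{(q^{d_i}-1)/\ell}=N_{\F_{q^h}/\F_q}\big(\operatorname{Res}(Q_{i,0},Q_{j,a})\big)^{(q-1)/\ell}.$$
The first claim follows from the symmetry of the resultant up to sign. For fixed $i$ there are $O(r)$ polynomials $Q_{j,a}$, and they are squarefree and pairwise coprime. The second claim thus follows from Theorem \ref{Weil}.
\end{proof}

\subsection{The action of Frobenius and its invariant form}

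The following construction is a form of the Gassner representation in the pro-$\ell$ setting of Ihara \cite{Iha}. The form $\kappa$ is a variant of the one found by Squier \cite{Squ}.

Let $R$ be a commutative $\Z_\ell$-algebra with an involution $*$. A \emph{system of weights} is a family of elements $t_i\in R^\times$ of $\ell$-power order, with $t_i^*=t_i^{-1}$ and $t_i^{q^{d_i}}=t_i$. Put
$$\mathbf g(t;c,c')=\begin{pmatrix}1&(t-1)c'&(1-t)cc'\\0&t&(1-t)c\\0&0&1\end{pmatrix}.$$
This matrix is a conjugate of $\operatorname{diag}(1,t,1)$ by a matrix independent of $t$. A direct computation gives
\begin{equation}\label{conj}
\mathbf h\,\mathbf g(t;c,c')\,\mathbf h^{-1}=\mathbf g\big(t;\,\eta c+z,\,\eta^{-1}(c'+z')\big)\quad\text{for}\quad \mathbf h=\begin{pmatrix}1&z'&\kappa\\0&\eta&z\\0&0&1\end{pmatrix}.
\end{equation}

We index the coordinates of $R^n$ by the pairs $(i,\nu)$, and we call those with a given $i$ the $i$-th \emph{block}. For $c,b\in R^n$, let $\rho_{c,b}$ be the representation of $\Pi_\xi$ which sends $\sigma_{i,\nu}$ to $\mathbf g(t_i;c_{i,\nu},b_{i,\nu}^*)$. By (\ref{conj}) it has the form
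$$\rho_{c,b}(w)=\begin{pmatrix}1&\chi(w)z_w(b)^*&\kappa_w(c,b)\\0&\chi(w)&z_w(c)\\0&0&1\end{pmatrix},$$
where $\chi$ is the character with $\chi(\sigma_{i,\nu})=t_i$. For $w=\gamma_\infty$ we simply write $\eta$, $z$ and $\kappa$ for $\chi(w)$, $z_w$ and $\kappa_w$. Multiplying out words and passing to the limit, we find
\begin{align}
z_w(c)&=\sum_{i,\nu}(1-t_i)D_{i,\nu}(w)\,c_{i,\nu},\label{fox}\\
\kappa(c,b)&=\sum_{i,\nu}q^{-\nu}(1-t_i)\,c_{i,\nu}b_{i,\nu}^*+\sum_{i,\nu,j,\nu'}(1-t_i)(1-t_j)K_{i,\nu,j,\nu'}\,c_{i,\nu}b_{j,\nu'}^*.\label{fox2}
\end{align}
The Fox derivatives $D_{i,\nu}(w)$ and the coefficients $K_{i,\nu,j,\nu'}$ are polynomials in $t_1,\dots,t_r$ over $\Z_\ell$, and these polynomials do not depend on the system of weights.

Define a linear map $\Phi$ on $R^n$ by
$$(\Phi c)_{i,\nu}=c_{i,\nu+1}\quad(\nu<d_i-1),\qquad(\Phi c)_{i,d_i-1}=\chi(w_i)c_{i,0}+z_{w_i}(c).$$
By (\ref{tame}) and (\ref{conj}) we have $\rho_{c,b}(\varphi w\varphi^{-1})=\rho_{\Phi c,\Phi b}(w)$. Let $\one=(1,\dots,1)$, and note that $\Phi\one=\one$.

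\begin{lem}\label{Form}
Suppose that $\eta$ is a power of $\omega$. Put $(\mu,\mu')=(q,q(q-1)/2)$ if $\eta=1$, and $(\mu,\mu')=(1,\eta(q-1)/(1-\eta))$ otherwise. Then $\mu'\in\Z_\ell[\omega]$, and
\begin{itemize}
\item[i)] $z(\Phi c)=\mu z(c)$ and $\kappa(\Phi c,\Phi b)=q\kappa(c,b)+\mu'z(c)z(b)^*$;
\item[ii)] $z(\one)=1-\eta$, \ $\kappa(c,\one)=z(c)$ and $\kappa(\one,b)=-\eta z(b)^*$;
\item[iii)] $\kappa(c,b)+\kappa(b,c)^*=z(c)z(b)^*$.
\end{itemize}
\end{lem}

\begin{proof}
For i), compute $\rho_{\Phi c,\Phi b}(\gamma_\infty)=\rho_{c,b}(\gamma_\infty)^q$. For ii), note that by (\ref{conj}) adding $\one$ to $c$ or to $b$ conjugates $\rho_{c,b}$ by an elementary matrix. For iii), consider the automorphism which inverts a matrix, reflects it in its antidiagonal and applies $*$. It sends $\mathbf g(t;c,b^*)$ to $\mathbf g(t;-b,-c^*)$, hence $\rho_{c,b}$ to $\rho_{-b,-c}$. It remains to compare the upper right entries at $\gamma_\infty$.
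\end{proof}

\subsection{The matrices attached to a configuration}\label{S23}

We now suppose that $R$ is an algebra over $\Z_\ell[\omega][T^{\pm1}]$, with $\omega^*=\omega^{-1}$ and $T^*=q/T$. Let $\mathbf e_0,\dots,\mathbf e_r$ be the standard basis of $R^{r+1}$. For $a=(a_0,\dots,a_r)\in R^{r+1}$ we put
$$(Ea)_{i,\nu}=T^\nu a_i+\lambda(1+T+\dots+T^{\nu-1})a_0,$$
$$\Theta a=T\,Ea+\lambda a_0\one,\qquad Fa=\Phi Ea,\qquad y(a)=z(Ea).$$
The maps $E$ and $\Theta$ depend only on the shape. The vectors $Fa$ and $\Theta a$ agree except in the last coordinate of each block. Writing $\iota_i$ for the last basis vector of the $i$-th block, we thus have $Fa=\Theta a+\sum_i(Ma)_i\,\iota_i$, where $M$ is the $r\times(r+1)$ matrix given by
\begin{equation}\label{M}
(Ma)_i=(\chi(w_i)-T^{d_i})a_i-\lambda(1+T+\dots+T^{d_i-1})a_0+z_{w_i}(Ea).
\end{equation}
Lemma \ref{Form} gives
\begin{equation}\label{zF}
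z(Fa)=\mu y(a),\qquad z(\Theta a)=Ty(a)+\lambda(1-\eta)a_0,
\end{equation}
\begin{multline}\label{star}
\kappa(Fa,Fb)-\kappa(\Theta a,\Theta b)\\=\mu'y(a)y(b)^*-\lambda^*Ty(a)b_0^*+\eta\lambda T^*a_0y(b)^*-\lambda\lambda^*(1-\eta)a_0b_0^*.
\end{multline}

The \emph{standard weights} are $t_i=\omega^{e_i}$. For these weights, let $M_\alpha$ be the matrix over $\O$ obtained by setting $T=\alpha$. Let $M_\beta$ be obtained by first applying $*$ to each entry and then setting $T=\alpha$. Thus $M_\beta$ is the analogue of $M_\alpha$ for the pair $(\beta,\omega^{-1})$, and what we prove about $M_\alpha$ in this section and the next one holds for $M_\beta$ too.

The matrix $M_\alpha$ kills the \emph{translation vectors} $((1-\alpha)\tau/\lambda,\tau,\dots,\tau)$, because $E$ maps them to $\tau\one$. If $i$ has type $1$, then $1+\alpha+\dots+\alpha^{d_i-1}$ is a unit. So for $a\in\O^{r+1}$ with $M_\alpha a\equiv0\bmod\lambda$ we have $(1-\alpha)a_i\in\lambda\O$. We can then subtract the translation vector with $\tau=a_i$ and obtain an integral vector with the same image under $M_\alpha$. We call this \emph{translating $a$ at $i$}.

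For a position $i_0$ of type $1$, we define a square matrix $A_\alpha(i_0)$ over $\O$ as follows. Delete the column $i_0$ of $M_\alpha$, divide the row $i_0$ by $\lambda$, and divide every other row $i$ by a generator of $(\lambda,\alpha^{d_i}-1)$. We regard $A_\alpha(i_0)$ as acting on the vectors with $a_{i_0}=0$. We define $A_\beta(i_0)$ in the same way.

\begin{lem}\label{Sing}
If $D$ is resonant, then $\det A_\alpha(i_0)=\det A_\beta(i_0)=0$.
\end{lem}

\begin{proof}
The space $H_\omega(D)$ embeds in $H^1(\Pi_\xi,\chi)$. The cocycles are the maps $w\mapsto z_w(c)$, and geometric Frobenius acts on them by precomposition with $w\mapsto\varphi w\varphi^{-1}$, that is, by $\Phi$. Hence $\Phi c=\alpha c$ for some $c\neq0$. Then $c=Ea$ with $a_0=0$ and $M_\alpha a=0$. Since $\alpha\neq1$, the vector $a$ is not a translation vector. Subtracting one gives a non-zero solution with $a_{i_0}=0$. The same argument applies to $\beta$ and $H_{\omega^{-1}}(D)$.
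\end{proof}

\section{Kernels over the residue field}\label{S3}

Call a position $i$ \emph{active} if $\alpha^{d_i}\equiv1\bmod\lambda$. Positions of type $0$ are active. Put
$$l_{ij}=\sum_\nu\varepsilon_{j,\nu}(w_i),\qquad L_{ij}=\sum_\nu\alpha^\nu\varepsilon_{j,\nu}(w_i)\in\O/\pi.$$
If $i\neq i_0$ is not active, then the row $i$ of $A_\alpha(i_0)$ modulo $\pi$ gives the equation $a_i=0$. If $i$ is active, or if $i=i_0$, then by (\ref{fox}) and (\ref{M}) it gives
\begin{equation}\label{row}
\Big(\frac{1-\alpha^{d_i}}{\lambda}+\sum_je_jl_{ij}\Big)a_i-\sum_je_jL_{ij}a_j-(1+\dots+\alpha^{d_i-1})a_0=0,
\end{equation}
where the first term is absent for $i=i_0$. The row $i_0$ therefore expresses $a_0$ in terms of the other coordinates. When $i$ has type $0$, both $(1-\alpha^{d_i})/\lambda$ and the coefficient of $a_0$ vanish modulo $\pi$.

\begin{lem}\label{Tight}
Let $I$ be a set of positions of type $0$, of bounded size and possibly empty. Let $V_I$ be the kernel modulo $\pi$ of $A_\alpha(i_0)$ with the rows and columns in $I$ deleted. Then $\P(\dim V_I\ge j)\le 2^{9-j}+o(1)$.
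\end{lem}

\begin{proof}
Choose a large position $i_1\notin I\cup\{i_0\}$. We have $\dim V_I\le2+\operatorname{corank}\mathbf A$, where $\mathbf A$ is the square matrix of the system (\ref{row}) on the active positions outside $I\cup\{i_0,i_1\}$. By Lemma \ref{Link} applied to $i_1$, the vector $(\sum_je_jl_{ij})_{i\neq i_1}$ is uniform and independent of $(\xi_i)_{i\ne i_1}$, up to a negligible error. We may thus replace it by a fixed vector. After this, the entry $(i,j)$ of $\mathbf A$ depends only on $\xi_i$ and $\xi_j$.

Start from the small positions and add the large ones one at a time. By Lemma \ref{Link}, the off-diagonal entries of the new row are independent and uniform in $\F_\ell(\alpha\bmod\pi)$, up to a negligible error. The same is true of the new column. Such a vector lies in a given subspace of codimension $c$ with probability at most $2^{-c}$, since its other coordinates determine $c$ of them. The corank $c$ never increases by more than $1$. It decreases by $1$ if the new row is outside the row space and the new column is outside the column space, which has probability at least $1-2^{1-c}-o(1)$.

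The mean value $x$ of $2^c$ is therefore replaced at each step by at most $\frac34x+16$. It starts below $2^{(\log n)^{2/3}}$ and there are $\gg\log n$ steps, so it ends below $65$ for large $n$. We conclude by Markov's inequality.
\end{proof}

\begin{lem}\label{Spread}
Fix $K\geq1$ and a position $i_0$ of type $1$. With probability $1-o(1)$ the following hold.
\begin{itemize}
\item[i)] Every non-zero vector in the kernel of $A_\alpha(i_0)$ modulo $\pi$ is non-zero at $K$ or more positions of type $0$.
\item[ii)] No non-zero $x\in(\O/\pi)^r$ supported on the small positions satisfies $\sum_jl_{ij}x_j=0$ for all $i$ of type $0$.
\end{itemize}
\end{lem}

\begin{proof}
i) Let $I$ be a set of positions of type $0$, of fixed size. A kernel vector $a$ which vanishes on $I$ lies in $V_I$ and satisfies $\sum_{j\notin I}e_jL_{ij}a_j=0$ for each $i\in I$. If $a\neq0$, then $a_j\neq0$ at some active position $j$.

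By Lemma \ref{Link}, the space $V_I$ depends on $(\xi_i)_{i\in I}$ only through the sum over $i\in I$ of the vectors $(\lk_{ij})_{j\notin I}$. Given this sum and the $\xi_j$ with $j\notin I$, any $|I|-1$ of these vectors are independent and uniform, up to a negligible error. So a given non-zero $a\in V_I$ satisfies the equations with probability at most $2^{1-|I|}+o(1)$. By Lemma \ref{Tight}, the probability that some non-zero kernel vector vanishes on $I$ can be made as small as we wish by taking $|I|$ large. We apply this to $K$ disjoint sets $I$.

ii) There are $n^{o(1)}$ such vectors $x$. By Lemma \ref{Link}, each one satisfies the equations with probability at most $2^{-(\log n)/3g}$, up to a negligible error.
\end{proof}

\section{Varying one prime factor}

\subsection{Neighbouring configurations}\label{S41}

Let $k\ge4$ be even, and let $S=\{Y_1,\dots,Y_k,P,B\}$ be a set of $k+2$ large positions with exponent $1$. Let $h$ be a common divisor of $g$, $d_P$ and $d_B$. Choose a multiple $g'$ of $g$ with $\alpha^{g'}\equiv q^{g'}\equiv1\bmod\lambda^{k+4}$, and put
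$$R_0=\Z_\ell[\omega][T]/(\lambda^{k+4},T^{g'}-1).$$
This is a finite ring with involution, and $T\mapsto\alpha$ maps it to $\O/\lambda^{k+4}$. We consider the standard weights in $R_0$.

If $\ell=2$ and $P$ and $B$ have type $0$, we also consider two \emph{deformed} systems of weights in $R_1=R_0[t]/(t^4-1)$, where $t^*=t^{-1}$. They are obtained by replacing either $t_P$ or $t_B$ by $t$. They specialize to the standard weights at $t=-1$. They also have the same $\eta=\pm1$, because $\sum_{\nu<d}q^{-\nu}\equiv0\bmod4$ when $4\mid d$.

In each block we single out four \emph{basic vectors}, supported on that block:
$$(T^\nu)_\nu,\qquad(1+\dots+T^{\nu-1})_\nu,\qquad(1)_\nu,\qquad\iota_i.$$
The formulas of Section \ref{S23} express $Ea$ and $\Theta a$ in terms of the first three kinds, and $Fa$ in terms of all four. By a \emph{coefficient} we mean one of the $O(r^2)$ quantities
$$\chi(w_l),\qquad z_{w_l}(c),\qquad z(c),\qquad\kappa(c,b),$$
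where $c$ and $b$ are basic vectors. Its \emph{indices} are $l$ and the blocks of $c$ and $b$, whichever occur, so there are at most two. If $i$ is not an index and we set $t_i=1$, then the $\sigma_{i,\nu}$ act trivially, and the coefficient no longer depends on $\xi_i$. A \emph{lower coefficient} is the value of a coefficient after setting $t_i=1$ for all $i$ in a non-empty subset of $S\setminus\{B\}$ which contains none of its indices.

\begin{defi}
Two configurations $\xi$ and $\xi'$ are neighbours if they agree outside the position $B$ and have the same lower coefficients, for each of the systems of weights above. For any quantity $x$ attached to a configuration, we then write $\partial x=x(\xi')-x(\xi)$.
\end{defi}

Put $\Delta=\prod_{i\in S}(t_i-1)$. It equals $\lambda^{k+2}$ for the standard weights and $\lambda^{k+1}(t-1)$ for the deformed ones.

\begin{lem}\label{Var}
Let $\xi$ and $\xi'$ be neighbours, let $c$ and $b$ be basic vectors, and let $R$ be $R_0$ or $R_1$ according to the weights.
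\begin{itemize}
\item[i)] Both $\partial z(c)$ and $\partial\kappa(c,b)$ lie in $\Delta R$. If $c$ and $b$ belong to the same block $i$, then $\partial\kappa(c,b)\in(t_i-1)\Delta R$.
\item[ii)] For $j\geq1$ we have $\partial M_{lj}\in(t_j-1)\prod_{i\in S\setminus\{l,j\}}(t_i-1)R$. For $j=0$ we have $\partial M_{l0}\in\lambda\prod_{i\in S\setminus\{l\}}(t_i-1)R$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x$ be a coefficient, and let $I$ be the set of positions of $S\setminus\{B\}$ which are not indices of $x$. Put $\tilde x=\sum_{I'\subset I}(-1)^{|I'|}x|_{t_i=1\ (i\in I')}$. The lower coefficients agree, so $\partial x=\partial\tilde x$. As a polynomial in the weights, $\tilde x$ is divisible by $\prod_{i\in I}(t_i-1)$ times the factors $1-t_j$ displayed in (\ref{fox}) and (\ref{fox2}). The first sum in (\ref{fox2}) does not contribute to $\tilde x$. If $B$ is not an index, then $\partial\tilde x$ vanishes at $t_B=1$, which gives a further factor $t_B-1$. This proves i).

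It also shows that $\partial\chi(w_l)\in\lambda^2R$. Distinct monomials in $\omega$ and $t$ are not congruent modulo $\lambda^2$, so $\partial\chi(w_l)=0$. Now ii) follows from (\ref{M}).
\end{proof}

All these variations are divisible by $\lambda^k$, so the product of any two of them vanishes in $R$. Thus $\partial$ obeys the Leibniz rule. We have $\partial Fa=\sum_l(\partial Ma)_l\iota_l$, and (\ref{star}) yields
\begin{multline}\label{dstar}
\kappa(\partial Fa,Fb)+\kappa(Fa,\partial Fb)+(\partial\kappa)(Fa,Fb)-(\partial\kappa)(\Theta a,\Theta b)\\
=\mu'\big(\partial y(a)\,y(b)^*+y(a)\,\partial y(b)^*\big)-\lambda^*T\,\partial y(a)\,b_0^*+\eta\lambda T^*a_0\,\partial y(b)^*.
\end{multline}

For the standard weights, the last coordinate of the $l$-th block of $Fb$ is congruent to $b_l$ modulo $\lambda$. By (\ref{fox2}) we get $\kappa(\iota_l,Fb)\equiv(1-t_l)b_l^*$ and $\kappa(Fa,\iota_l)\equiv(1-t_l)a_l$ modulo $\lambda^2$. Moreover $\partial M_{lj}$ is divisible by $\lambda^{k+1}$, and by $\lambda^{k+2}$ unless $l$ and $j$ are distinct elements of $S$. Therefore, modulo $\lambda^{k+3}$,
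\begin{equation}\label{lead}
\kappa(\partial Fa,Fb)\equiv-\lambda\sum_{\substack{l,j\in S\\ l\neq j}}\partial M_{lj}\,a_jb_l^*,\qquad
\kappa(Fa,\partial Fb)\equiv-\lambda\sum_{\substack{l,j\in S\\ l\neq j}}\partial M_{lj}^*\,a_lb_j^*.
\end{equation}

\begin{defi}
The top coefficient $\Xi(\xi)\in\F_\ell[T]/(T^h-1)$ is the coefficient of the monomial $(t_{Y_1}-1)\cdots(t_{Y_k}-1)$ in $\sum_\nu T^\nu D_{P,\nu}(w_B)$, when this is expanded modulo $\ell$ in powers of all the $t_i-1$.
\end{defi}

For the standard weights, the proof of Lemma \ref{Var} gives more precisely
\begin{equation}\label{top}
\partial M_{BP}\equiv-\lambda^{k+1}\,\partial\Xi \mod \lambda^{k+1}(\lambda,T^h-1).
\end{equation}

\subsection{A linear relation between neighbours}\label{S42}

Put $\theta=\lambda^{k+6}(q-\alpha)(q-\beta)\neq0$. In this section and the next one, $\xi$ and $\xi'$ are neighbours, and $u,v\in\O^{r+1}$ satisfy
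\begin{equation}\label{hyp}
M_\alpha(\xi)u\equiv M_\beta(\xi')v\equiv0\bmod\theta,\qquad u_{Y_j}\equiv v_{Y_j}\equiv0\bmod\lambda^2\pi\quad(1\le j\le k).
\end{equation}
An expression which is linear in $a$ and in $b^*$ is \emph{evaluated} by substituting $T=\alpha$, $a=u$ and $b^*=v$. Let $U$ be the value of $y(a)$ at $\xi$, and let $V$ be the value of $y(b)^*$ at $\xi'$. Both lie in $\lambda\O$. By (\ref{zF}) and (\ref{hyp}),
\begin{equation}\label{UV}
(\mu-\alpha)U\equiv\lambda(1-\eta)u_0,\qquad(\mu-\beta)V\equiv\lambda^*(1-\eta^{-1})v_0\mod\theta.
\end{equation}

\begin{lem}\label{Null}
Modulo $\lambda^{k+4}$, the value of $\kappa(\partial Fa,Fb)$ is $\partial y(u)\,(\mu'V-\lambda^*\alpha v_0)$.
\end{lem}

\begin{proof}
We evaluate (\ref{star}) at $\xi'$. By (\ref{hyp}) we may replace $\Theta b$ by $Fb$, and $Fa-\Theta a$ by $\partial Fa$, so the left-hand side is the value we want. On the right-hand side, $y(a)$ takes the value $U+\partial y(u)$. It remains to see that
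$$\mu'UV-\lambda^*\alpha Uv_0+\eta\lambda\beta u_0V-\lambda\lambda^*(1-\eta)u_0v_0\equiv0\bmod\lambda^{k+4}.$$
If $\eta=1$, then $U\equiv V\equiv0$ by (\ref{UV}). Otherwise we eliminate $u_0$ and $v_0$ with (\ref{UV}), and we find $\eta UV/(1-\eta)$ times
$$(q-1)+\alpha(1-\beta)+\beta(1-\alpha)+(1-\alpha)(1-\beta),$$
which is zero.
\end{proof}

\begin{prop}\label{RelI}
If $\alpha^h\equiv1\bmod\pi$, then
$$\partial\Xi(\alpha)\,u_Pv_B+\partial\Xi(\beta)\,u_Bv_P\equiv0\bmod\pi.$$
\end{prop}

\begin{proof}
Take $a=\mathbf e_P$ and $b=\mathbf e_B$ in (\ref{dstar}). The right-hand side is divisible by $\lambda^{k+3}$. The columns $P$ and $B$ of $M$ have their entries in the ideal $\mathfrak b=(\lambda,T^h-1)$, which is stable under $*$. So the two terms with $\partial\kappa$ cancel modulo $\lambda^{k+2}\mathfrak b$. By (\ref{lead}) we obtain $\partial M_{PB}^*\equiv-\partial M_{BP}$ modulo $\lambda^{k+1}\mathfrak b$. Since $\lambda^*\equiv-\lambda\bmod\lambda^2$ and $k$ is even, (\ref{top}) gives
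$$\partial M_{PB}\equiv-\lambda^{k+1}\,\partial\Xi(T^*)\mod\lambda^{k+1}\mathfrak b.$$
By Lemma \ref{Null}, the value of $\kappa(\partial Fa,Fb)$ is divisible by $\lambda^{k+3}$. By (\ref{lead}) and (\ref{hyp}), it is congruent modulo $\lambda^{k+2}\pi$ to $\lambda^{k+2}$ times the expression in the statement.
\end{proof}

\subsection{The diagonal case}\label{S43}

Proposition \ref{RelI} says nothing when $\ell=2$, $\alpha\equiv1$ and $u\equiv v$ modulo $\pi$. In that situation we go one power of $2$ further.

\begin{prop}\label{RelII}
Assume that $\ell=2$, that $\alpha\equiv1\bmod\pi$, that $P$ and $B$ have type $0$, and that $h=g$. Assume also that $u_i\equiv v_i\bmod\pi$ for $1\le i\le r$, and that $u_P\equiv u_B\equiv v_P\equiv v_B\equiv1\bmod4\pi$. Then
$$\partial\Xi(\alpha)+\partial\Xi(\beta)\equiv0\bmod2\pi.$$
\end{prop}

\begin{proof}
Here $\lambda=\lambda^*=-2$ and $\mu'=(\mu^2-q)/2$. Let $\m=(2,T-1)\subset R_0$ and $\n=(2,T-1,t-1)\subset R_1$.

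\medskip\noindent\textit{Step 1: an almost Hermitian form.} This step is valid for all three systems of weights. Consider the free $R$-module on the $4r$ basic vectors. We view $\Theta a$ and $Fa$ as elements of this module, where $\Theta a$ has no component along the $\iota_l$. By Lemma \ref{Form} iii), the form
$$\kappa_0(c,b)=(\partial\kappa)(c,b)-(\partial z)(c)\,z(b)^*$$
is skew-Hermitian. By Lemma \ref{Var} its entries lie in $\Delta R$, and in $(t_i-1)\Delta R$ on the block $i$. Fix an order on the basis and let $\varsigma$ be the strictly upper triangular part of $\kappa_0$. We define
\begin{multline*}
H(a,b)=\kappa(\partial Fa,Fb)+\varsigma(Fa,Fb)-\varsigma(\Theta a,\Theta b)\\+(\partial z)(Fa)\,z(Fb)^*-\frac{\mu^2+q}{2}\,\partial y(a)\,y(b)^*+\eta\lambda T\,\partial y(a)\,b_0^*.
\end{multline*}
We claim that
\begin{equation}\label{herm}
H(a,b)-H(b,a)^*=-\sum_l\kappa_0(\iota_l,\iota_l)\,(Ma)_l(Mb)_l^*.
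\end{equation}
Indeed, Lemma \ref{Form} iii) and (\ref{zF}) give
\begin{gather*}
\kappa(\partial Fb,Fa)^*=z(Fa)z(\partial Fb)^*-\kappa(Fa,\partial Fb),\\
z(\partial Fb)+(\partial z)(Fb)=\mu\,\partial y(b),\qquad(\partial z)(\Theta a)=T\,\partial y(a).
\end{gather*}
With these, the left-hand side of (\ref{herm}) minus its right-hand side equals the left-hand side of (\ref{dstar}) plus
$$-\mu'\big(\partial y(a)\,y(b)^*+y(a)\,\partial y(b)^*\big)+\lambda T\,\partial y(a)\,b_0^*-\eta\lambda T^*a_0\,\partial y(b)^*,$$
and this sum is zero by (\ref{dstar}).

For the standard weights, all entries of $M$ lie in $\m$. So the entries $H_{ij}=H(\mathbf e_j,\mathbf e_i)$, which lie in $\Delta R_0$, satisfy $H_{ji}\equiv H_{ij}^*\bmod2\Delta\m$.

\medskip\noindent\textit{Step 2: the value of $H$ is zero modulo $2^{k+4}$.} The two terms with $\varsigma$ cancel by (\ref{hyp}), and $(\partial z)(Fa)$ takes the value $\alpha\,\partial y(u)$. By Lemma \ref{Null}, the value of $H$ is $\partial y(u)$ times
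$$\mu'V-\lambda\alpha v_0+\alpha\mu V-\frac{\mu^2+q}2V+\eta\lambda\alpha v_0=\alpha\big((\mu-\beta)V-\lambda(1-\eta)v_0\big),$$
which vanishes by (\ref{UV}).

\medskip\noindent\textit{Step 3: the diagonal entries lie in $2\Delta\m$.} Fix $0\le j\le r$, and take a deformed system in which the weight $t$ is not at the position $j$. We first check that $H_{jj}\in2\Delta R_1$. Outside the block $j$, all components of $F\mathbf e_j$ and $\Theta\mathbf e_j$ are divisible by $2$; for $j=0$ this holds in every block. We deduce the following.
\begin{itemize}
\item For $l\neq j$ we have $\kappa(\iota_l,F\mathbf e_j)\in2(t_l-1)R_1$ and $(t_l-1)\partial M_{lj}\in\Delta R_1$. For $l=j$ we have $\kappa(\iota_j,F\mathbf e_j)\in2R_1$ and $\partial M_{jj}\in\Delta R_1$. This deals with the first term of $H$.
\item The entries of $\varsigma$ on the block $j$ lie in $2\Delta R_1$. Its other entries get multiplied by $2$.
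\item Each of the last three terms is an element of $\Delta R_1$ times an element of $2R_1$.
\end{itemize}
So $H_{jj}=2^{k+2}(t-1)x$ for some $x\in R_1$. The right-hand side of (\ref{herm}) for $a=b=\mathbf e_j$ lies in $2\Delta\n^2$, since $M_{jj}\in\n$ and $M_{lj}\in2R_1$ for $l\neq j$.

We divide (\ref{herm}) by $2^{k+2}$ and pass to $R_1/(2,T-1,(t-1)^3)=\F_2[Z]/(Z^3)$, where $Z=t-1$ and $Z^*=Z+Z^2$. We obtain $Zx=(Zx)^*$. The difference of the two sides is $x(0)Z^2$, so $x\in\n$. Setting $t=-1$ shows that $H_{jj}\in2^{k+3}\m=2\Delta\m$ for the standard weights.

\medskip\noindent\textit{Step 4: conclusion.} We now use the standard weights, and we evaluate $H(a,b)=\sum H_{ij}a_jb_i^*$ modulo $2\Delta\pi$. The diagonal terms vanish by Step 3, and the terms involving some $Y_j$ vanish by (\ref{hyp}).

The row $Y_1$ of (\ref{M}) shows that $u_0\equiv v_0\bmod\pi$. Put $d_0=0$, $u_j^\sharp=(1-\alpha^{d_j})u_j/2$ and $v_j^\sharp=(1-\beta^{d_j})v_j/2$. The row $j$ of (\ref{M}) shows that these are integral and that $u_j^\sharp\equiv v_j^\sharp\bmod\pi$.

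Let $i\neq j$ be two indices which are not both in $S$. By (\ref{lead}) and the definition of $H$, there are $x_1,x_2,x_3\in R_0$ such that
$$H_{ij}=\Delta\big(2x_1+(1-T^{d_j})x_2+(1-T^{d_i})^*x_3\big).$$
The involution is trivial modulo $\m$. Hence the entries $(i,j)$ and $(j,i)$ together contribute
$$2\Delta\big(x_1(u_jv_i+v_ju_i)+x_2(u_j^\sharp v_i+v_j^\sharp u_i)+x_3(u_jv_i^\sharp+v_ju_i^\sharp)\big)\equiv0\bmod2\Delta\pi.$$

Finally, by (\ref{lead}) and (\ref{top}), we have $H_{BP}=\Delta\,\Xi_1$ with $\Xi_1\equiv\partial\Xi\bmod(2,T^g-1)$. The entries $(B,P)$ and $(P,B)$ thus contribute $\Delta(\Xi_1(\alpha)+\Xi_1(\beta))$. The map $x\mapsto x(\alpha)+x(\beta)\bmod2\pi$ kills the ideal $(2,T^g-1)$, so the result follows from Step 2.
\end{proof}

\begin{rmq}
Step 3 is the counterpart in our setting of the triviality of the involution spin, which was proved by Koymans and Pagano (see \cite[Section 1.2]{KPS}). Proposition \ref{RelII} plays the role that the quartic spin symbol plays in \cite{KPS}.
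\end{rmq}

\subsection{An equidistribution result for the top coefficients}\label{S44}

Put $N=\lceil(\log n)^{4k+13}\rceil$. Fix the $\xi_i$ for $i\notin S$. For each $i\in S\setminus\{B\}$, fix a set $\mathcal X_i$ of $N$ elements of degree $d_i$. We assume that all these fixed elements are pairwise non-conjugate, and we call $\mathcal X=\prod\mathcal X_i$ a \emph{grid}. A choice of $\xi_B$ gives a configuration for each point of $\mathcal X$, and hence a vector of top coefficients
$$\mathbf\Xi(\xi_B)\in\mathcal T:=\big(\F_\ell[T]/(T^h-1)\big)^{\mathcal X}.$$
Note that $\log|\mathcal T|\asymp N^{k+1}$. From now on, implied constants may depend on $k$.

\begin{prop}\label{Equi}
For every $\mathbf x\in\mathcal T$, we have $\P(\mathbf\Xi(\xi_B)=\mathbf x)\le e^{O(N^k)}/|\mathcal T|$.
\end{prop}

\begin{proof}
Let $\mathcal R$ be the commutative $\F_\ell$-algebra generated by variables $Z_x$, for $x\in\mathcal X_{Y_1}\cup\dots\cup\mathcal X_{Y_k}$, subject to $Z_xZ_{x'}=0$ whenever $x$ and $x'$ (equal or not) lie in the same set. Let $\mathfrak a$ be the ideal generated by the $Z_x$. Then $\mathfrak a^{k+1}=0$ and $\dim\mathcal R/\mathfrak a^k=O(N^{k-1})$.

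Let $\Gamma\simeq(\Z/\ell\Z)^{kN}$ be the group generated by the $1+Z_x$, and let $W$ be the free $\mathcal R[T]/(T^h-1)$-module with basis $(f_x)_{x\in\mathcal X_P}$. We define a surjection $\rho:\Pi\to W\rtimes\Gamma$ as follows. It kills the inertia at all finite points which are not conjugate to an element of some $\mathcal X_i$. For $0\le\nu<\deg x$, it sends $\varphi^\nu\gamma_x\varphi^{-\nu}$ to $1+Z_x\in\Gamma$ if $x\in\mathcal X_{Y_j}$, and to $T^\nu f_x\in W$ if $x\in\mathcal X_P$. By the definition of the Fox derivatives, $\mathbf\Xi(\xi_B)$ is the list of the coefficients of the $Z_{x_1}\cdots Z_{x_k}f_x$ in the $W$-component of $\rho(w_B)$.

The relation $\rho(\varphi w\varphi^{-1})=T\rho(w)T^{-1}$ holds for all the generators above, except possibly those with $\nu=\deg x-1$. For these, by (\ref{tame}) and because $h\mid d_P$, the two sides differ by a commutator, hence by an element of $\mathfrak aW$. Let $W_0$ be the submodule generated by these $(k+1)N$ elements. Each of them is killed by $\mathfrak a^k$, so $\dim W_0=O(N^k)$. Sending $\varphi$ to $T$, we obtain a surjection
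$$\Pi\rtimes\varphi^{\widehat\Z}\longrightarrow G:=(W/W_0)\rtimes(\Gamma\times\Z/h\Z).$$
It defines a tame Galois extension of $\F_q(X)$, ramified at $O(nN)$ points. Its geometric Galois group $G_0$ satisfies $|G_0|\geq|\mathcal T|e^{-O(N^k)}$.

We have $\dim W/\mathfrak a^kW=O(N^k)$. So the condition $\mathbf\Xi(\xi_B)=\mathbf x$ leaves $e^{O(N^k)}$ possibilities for $\rho(w_B)$. Since $h\mid d_B$, the Frobenius element $w_B^{-1}\varphi^{d_B}$ maps to the class of $\rho(w_B)^{-1}$ in $G_0$. Every element of $G_0$ commutes with the image of $\mathfrak a^kW$, so its conjugacy class in $G$ has $e^{O(N^k)}$ elements. The Frobenius class at $\xi_B$ is thus confined to a set of size $e^{O(N^k)}$, and we apply Theorem \ref{Cheb}. Its error term is smaller than $1/|\mathcal T|$, because $\log|G|$ and $\log|\mathcal T|$ are $(\log n)^{O(1)}$ and $B$ is large.
\end{proof}

\subsection{Proofs of the main results}\label{S45}

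\begin{proof}[Proof of Theorem \ref{ThA}]
Suppose that the theorem fails. By Section \ref{S12} and Lemma \ref{Shape}, there are a pair $(\alpha,\omega)$, a number $\delta>0$, and a sequence of regular shapes with $n\to+\infty$, for each of which $D$ is resonant with probability at least $\delta$. For each shape we fix a position $i_0$ of type $1$, and we write $A_\alpha$ and $A_\beta$ for $A_\alpha(i_0)$ and $A_\beta(i_0)$.

\medskip\noindent\textit{Step 1: a gap in the elementary divisors.} Let $\nu_m$ be the total number of elementary divisors of $A_\alpha$ and $A_\beta$ which are divisible by $\pi^m$, including the zero ones. It is non-increasing in $m$, and the laws of $\nu_1$ are tight by Lemma \ref{Tight}. After passing to a subsequence, the law of $(\nu_1,\dots,\nu_m)$ converges for every $m$. The limiting random sequence is almost surely eventually constant. Hence there is $m_0\ge1$ such that, for every fixed $m\ge m_0$ and all large $n$,
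$$\P(\nu_m\neq\nu_{m_0})\le\delta/1000.$$

Define $m_1$ by $\pi^{m_1}\O=\pi^{m_0+1}\lambda^2\O$. Choose an even $k\ge4$ such that $\pi^{m_1}\mid\lambda^k$, and then $m_2\ge m_1$ such that $\theta\mid\pi^{m_2}$. We say that $\xi$ has a \emph{gap} if $\nu_{m_2}=\nu_{m_0}$. In that case, by the Smith normal form, every solution of $A_\alpha u\equiv0\bmod\pi^{m_1}$ is congruent modulo $\lambda^2\pi$ to a solution modulo $\theta$. The same holds for $A_\beta$.

\medskip\noindent\textit{Step 2: tests.} A \emph{test} $\tau$ consists of $Y_1,\dots,Y_k,P,B$ and $h$ as in Section \ref{S41}, together with a non-zero additive map $f$ from $\F_\ell[T]/(T^h-1)$ to $\O/\pi$ or to $\O/\lambda\pi$. There are $O((\log n)^{2k+4})$ tests.

We say that $\xi$ \emph{admits} $\tau$ if $Y_1$ has type $1$ and there are solutions of $A_\alpha u\equiv A_\beta v\equiv0\bmod\pi^{m_1}$ whose translates $\hat u$ and $\hat v$ at $Y_1$ vanish modulo $\lambda^2\pi$ at $Y_1,\dots,Y_k$ and satisfy one of the following conditions.
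\begin{itemize}
\item[I.] We have $\alpha^h\equiv1\bmod\pi$ and $f(x)=x(\alpha)\hat u_P\hat v_B+x(\beta)\hat u_B\hat v_P\bmod\pi$.
\item[II.] The assumptions stated in Proposition \ref{RelII} hold for $\hat u$ and $\hat v$, and $f(x)=x(\alpha)+x(\beta)\bmod2\pi$.
\end{itemize}
This property depends only on $A_\alpha$ and $A_\beta$ modulo $\pi^{m_1}$. By Lemma \ref{Var}, neighbours with respect to any set $S$ have the same matrices modulo $\lambda^k$, so they admit the same tests.

Suppose that $\xi$ admits $\tau$, that $\xi'$ is a neighbour of $\xi$ with respect to the positions of $\tau$, and that both have a gap. By Step 1 we can adjust $u$ at $\xi$, and $v$ at $\xi'$, so that their translates satisfy (\ref{hyp}). Propositions \ref{RelI} and \ref{RelII} then give
\begin{equation}\label{key}
f(\Xi(\xi))=f(\Xi(\xi')).
\end{equation}

\medskip\noindent\textit{Step 3: almost every resonant configuration admits a test.} Fix a set $\mathcal Y$ of $k|\O/\lambda^2\pi|^2$ positions of type $1$, and let $K=|\O/\lambda^2\pi|^2+1$. Outside an event of probability $o(1)$, the conclusions of Lemma \ref{Spread} hold for $A_\alpha(Y)$ and $A_\beta(Y)$ for all $Y\in\mathcal Y$. We assume this.

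If $D$ is resonant, Lemma \ref{Sing} gives primitive vectors $u$ and $v$ in the kernels of $A_\alpha$ and $A_\beta$. By the pigeonhole principle, $(u_Y,v_Y)$ modulo $\lambda^2\pi$ takes the same value at $k$ positions $Y_1,\dots,Y_k$ of $\mathcal Y$. By the row $i_0$, some $u_i$ with $i\geq1$ is a unit, whereas $u_{i_0}=0$. So $\hat u$ is non-zero modulo $\pi$, and by Lemma \ref{Spread} i) it is a unit at $K$ or more positions of type $0$. The same is true of $\hat v$.

Suppose first that at some position $P$ of type $0$, the coordinate $\hat u_P$ is a unit and $\hat v_P$ is not. We take $B$ of type $0$ such that $\hat v_B$ is a unit, and $h=g$. This gives a test of the form I.

Otherwise, by the pigeonhole principle and after multiplying $u$ and $v$ by units, there are two positions $P$ and $B$ of type $0$ where both $\hat u$ and $\hat v$ are congruent to $1$ modulo $\lambda^2\pi$. There are three cases.
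\begin{itemize}
\item If $\ell$ is odd or $\alpha\not\equiv1\bmod\pi$, then $\alpha^j+\beta^j$ is a unit for $j=0$ or $j=1$. We get a test of the form I with $h=g$.
\item If $\ell=2$, $\alpha\equiv1\bmod\pi$ and $\hat u_i\equiv\hat v_i\bmod\pi$ at all positions, we get a test of the form II. Its map $f$ is non-zero because $f(1)=2$.
\item In the remaining case, $x=(\hat u_i-\hat v_i)_{1\le i\le r}$ is non-zero modulo $\pi$. By (\ref{row}) it satisfies $\sum_jl_{ij}(x_j-x_i)\equiv0$ for all $i$ of type $0$. By Lemma \ref{Spread} ii), it is a unit at some large position $P'$, which differs from $Y_1,\dots,Y_k$ and $B$. Replacing $P$ by $P'$ and taking $h=1$ gives a test of the form I.
\end{itemize}

We order the tests, and we let $\mathcal E_\tau$ be the event that $\tau$ is the first test admitted by $\xi$. These events are disjoint, and their union has probability at least $\delta/2$ for large $n$. Those whose probability is less than $\delta/4$ divided by the number of tests account for at most $\delta/4$. Averaging over the others, we find a test $\tau$ such that
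\begin{equation}\label{tau}
\epsilon:=\P(\mathcal E_\tau)\gg(\log n)^{-2k-4},\qquad\P(\mathcal E_\tau\text{ holds and }\xi\text{ has no gap})\le\epsilon/100.
\end{equation}

\medskip\noindent\textit{Step 4: the contradiction.} Let $S$ be the set of positions of this test. Choose at random the $\xi_i$ for $i\notin S$ and a grid $\mathcal X$. We ignore the negligible event that two of the chosen elements, or one of them and $\xi_B$, are conjugate.

Say that two values of $\xi_B$ are in the same \emph{class} if they give neighbours at every point of $\mathcal X$. Each lower coefficient depends on at most $k$ coordinates of the grid and takes its values in a fixed finite ring. So there are $e^{O(r^2N^k)}$ classes. The set $\mathcal E\subset\mathcal X$ of the points where $\mathcal E_\tau$ holds depends only on the class of $\xi_B$.

Choose $\xi_B$ at random, then $\xi_B'$ at random in the same class. The two have the same law. Let $\mathcal N$ be the number of points of $\mathcal E$ at which $f(\mathbf\Xi(\xi_B))$ and $f(\mathbf\Xi(\xi_B'))$ differ. By (\ref{key}), one of the two configurations has no gap at each such point. Therefore (\ref{tau}) gives
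\begin{equation}\label{upper}
\mathbb E(\mathcal N)\le\Big(\frac1{50}+o(1)\Big)\epsilon N^{k+1}.
\end{equation}

Now fix $\xi_B$, and replace $\mathbf\Xi(\xi_B')$ by a uniform element of $\mathcal T$. Since $f\neq0$, the points of $\mathcal E$ then contribute to $\mathcal N$ independently, each with probability at least $1/2$. By Hoeffding's inequality \cite{Hoe}, the bound
\begin{equation}\label{lower}
\mathcal N\geq\frac{|\mathcal E|}2-\frac{\epsilon N^{k+1}}{10}
\end{equation}
fails for a proportion at most $\exp(-\epsilon^2N^{k+1}/50)$ of $\mathcal T$.

By Proposition \ref{Equi}, if $\xi_B'$ is chosen with no restriction on its class, then (\ref{lower}) fails with probability at most $\exp(O(N^k)-\epsilon^2N^{k+1}/50)$. Restricting $\xi_B'$ to the class of $\xi_B$ multiplies this bound by the inverse of the probability of that class. The average of this inverse over $\xi_B$ is the number of classes. Hence (\ref{lower}) fails with probability at most
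$$\exp\big(O(r^2N^k)-\epsilon^2N^{k+1}/50\big).$$
This is $o(\epsilon)$, because $r^2\le(\log n)^4$ and $\epsilon^2N\gg(\log n)^5$. Since $\mathbb E|\mathcal E|=(1+o(1))\epsilon N^{k+1}$, we obtain $\mathbb E(\mathcal N)\geq(2/5+o(1))\epsilon N^{k+1}$. This contradicts (\ref{upper}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{ThB} and \ref{ThC}]
If $\operatorname{Hom}_{\F_q}(J_D,\mathcal A)\neq0$, then $J_D$ and $\mathcal A$ have a common Frobenius eigenvalue $q^s$, and $L(s,\chi_D)=0$. There are finitely many possible values of $q^s$, so Theorem \ref{ThA} applies. The points of the twist of $\mathcal A$ by $D$ are the morphisms from the curve $Y^2=D(X)$ to $\mathcal A$ which change sign under the hyperelliptic involution. The constant ones form a finite group, and a non-constant one induces a non-zero homomorphism $J_D\to\mathcal A$. This proves Theorem \ref{ThB}.

The Frobenius eigenvalues of abelian varieties of dimension at most $b$ are algebraic integers of degree at most $2b$, all of whose conjugates have modulus $\sqrt q$. There are finitely many of them, so Theorem \ref{ThC} follows from Theorem \ref{ThA} in the same way.
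\end{proof}

\end{document}
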